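\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{reminder}[theorem]{Reminder}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathbf D}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\KK}{\mathcal K}
\newcommand{\uBP}{\underline{BP}}
\DeclareMathOperator{\Br}{Bar}
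\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\UConf}{UConf}
\DeclareMathOperator{\sk}{sk}

\title[Morava $K$-theory of iterated loop spaces]{The Morava $K$-theory of iterated loop spaces of spheres at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Morava $K$-theory of the $k$-fold loop space of an odd sphere, as a ring, at every height and at every prime $p>k$. At these primes this solves a problem of Ravenel. The answer is an explicit tensor product of exterior, polynomial, and truncated polynomial algebras.

As a consequence we obtain a product formula, with exponents independent of $p$, for the ranks of the Morava $K$-theory of all unordered configuration spaces of $\R^k$. The proof compares the symmetric power filtration of $K(\Z,k+1)$ with a filtration by degree on a complex of Dieudonn\'e modules.
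\end{abstract}

\maketitle

\section{Introduction}

The mod-$p$ homology of $\Omega^kS^N$ has a uniform description: for odd $p$ and $N>k$ it is a free graded-commutative algebra on classes built from Dyer--Lashof operations \cite{CLM}. The Morava $K$-theories $K(n)$ also have K\"unneth isomorphisms, so one can ask for a similar description of the Pontryagin ring $K(n)_*\Omega^kS^N$. This has turned out to be much harder.

Ravenel set out the problem in \cite{Rav}. He proposed a program, and a conjectural answer, resting on a hypothetical duality with the Ravenel--Wilson calculation for Eilenberg--Mac Lane spaces \cite{RW80}. At arbitrary height the case $k=2$ is due to Yamaguchi \cite{Yam}, and the cases $k=3,4$ to Tamaki \cite{Tam}. Langsetmo treated all $k$ at height one \cite{Lan}. More recently, Brantner, Hahn, and Knudsen computed the $p$th Snaith summand for all $k$ and $n$, and listed the higher summands as an open problem \cite{BHK}. We know of no calculation for any $k\geq5$ that covers all heights and all summands.

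We give such a calculation for every $k$, at all primes larger than $k$. Write $K_*Y=K(n)_*Y/(v_n-1)$, graded by parity; this is the same information as the $2$-periodic Morava $K$-theory of $Y$. The Snaith splitting $\Sigma^\infty_+\Omega^kS^N\simeq\bigoplus_r D_{k,r}$ \cite{Sna} gives $K_*\Omega^kS^N$ a second grading, by the \emph{weight} $r$. For $i=qn+\rho$ with $0\leq\rho<n$, define integers $e_{k,i}$ by
\begin{equation}\label{eq:e}
\sum_{k\geq1}e_{k,i}\,u^{k-1}=\frac1{1-u^2}\left(\frac{1-u^{2q}}{(1-u)^n}+\frac{u^{2q}}{(1-u)^\rho}\right).
\end{equation}
Put $o_{k,0}=1-e_{k,0}$, and $o_{k,i}=e_{k,i}-e_{k,i-1}$ for $i\geq1$.

\begin{theorem*}[\ref{thm:ring}, \ref{thm:series}]
Suppose that $n\geq1$, that $3\leq k<p$, and that $N>k$ is odd. Then the ring $K_*\Omega^kS^N$ is the tensor product of
\begin{enumerate}
\item an exterior algebra on finitely many odd generators, of which $o_{k,i}$ have weight $p^i$;
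\item a polynomial algebra on $\binom{n+(k-1)/2}{n}$ even generators if $k$ is odd, and on none if $k$ is even; and
\item truncated polynomial algebras on even generators, whose weights and heights are given by the finite intervals of Definition~\ref{def:intervals}.
\end{enumerate}
With $z^2=1$, the ranks of the Snaith summands are given by
\[
\sum_r\bigl(\dim K_0D_{k,r}+z\dim K_1D_{k,r}\bigr)t^r
=\prod_{i\geq0}\bigl(1+zt^{p^i}\bigr)^{o_{k,i}}\left(\frac{1-t^{p^{i+1}}}{1-t^{p^i}}\right)^{e_{k,i}}.
\]
\end{theorem*}

\begin{remark}
The bound on $p$ does not involve the height. Some bound is necessary for these formulas (Remark~\ref{rmk:sharp}), and we do not determine the answer when $p\leq k$. Our proof does not use the geometric structure hypothesized in \cite{Rav}, and we do not construct that structure or compare our generators with the ones predicted there.
\end{remark}

\subsection{Symmetric powers and Dieudonn\'e modules}

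Eilenberg--Mac Lane spaces do enter the calculation, as Ravenel expected. Filter $K(\Z,k+1)=\SP^\infty S^{k+1}$ by the finite symmetric powers. Poincar\'e duality identifies $K_*\Omega^kS^N$ with the dual of the $K$-homology of the associated graded object $X_{k+1}$. The $X_d$ are graded $\E_\infty$-algebras, and each is the bar construction on the previous one.

The even part of the Hopf algebra $K_*X_{k+1}$ has a Dieudonn\'e module $D$, and the Verschiebung $V$ on $D$ determines the dual ring. To describe it, let $\OO=\Zp[\pi]/(\pi^n-p)$. Place the following two-term complexes in homological degrees $1$ and $0$, take graded symmetric powers over $\Zp$, and set
\begin{equation}\label{eq:C}
C^l(i)=\Sym^l[\pi^{i+1}\OO\to\OO]\,\big/\,\Sym^l[\pi^{i+1}\OO\to\pi\OO].
\end{equation}
The inclusions $\pi^{i+1}\OO\subset\pi^i\OO$ make these into a tower $C^l(i)\to C^l(i-1)$.

\begin{theorem*}[\ref{thm:dieudonne}]
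Suppose that $3\leq k<p$. Then $D(K_*X_{k+1})$ is concentrated in weights that are powers of $p$, and
\[
D_{p^i}(K_*X_{k+1})\cong\bigoplus_{2l-j=k+1}H_j\bigl(C^l(i)\bigr).
\]
The operator $V$ is induced by the maps in the tower.
\end{theorem*}

\subsection{Two filtrations}

The proof of this has three steps. In Section~\ref{sec:pushouts} we show that the Dieudonn\'e modules of iterated bar constructions behave like a homology theory on $\E_\infty$-algebras, so that they can be computed from a simplicial resolution of $X_2$. In Section~\ref{sec:wilson} we build a resolution out of algebras that carry weights but, once the weights are forgotten, are retracts of group rings of Wilson spaces. The use of Wilson spaces to produce even $\E_\infty$-rings with polynomial homotopy follows Hahn, Raksit, and Wilson \cite{HRW}.

The result is a complex of modules over $\Zp[v,\tau]$, where $v$ is $v_n$ and $\tau$ records the symmetric power filtration. We want its fiber at $\tau=0$, while the Hopf ring of \cite{RW77} describes its fiber at $\tau=1$. Section~\ref{sec:linear} passes from one to the other by the following observation. Up to quasi-isomorphism, the generators of the complex that have weight $p^i$ lie in degrees between $2p^i$ and $2kp^i$. When $k<p$ these ranges are disjoint, and so the degree of a generator determines its weight.

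We compute the homology of $C^l(i)$ in Section~\ref{sec:ring}. Examples, even spheres, and configuration spaces are discussed in Section~\ref{sec:cases}.

\section{Symmetric powers}\label{sec:sym}

In this section we replace loop spaces by $\E_\infty$-algebras. Throughout, $p$ is odd and spectra are $p$-local. We use Quillen's splitting $BP\to MU\to BP$ and the resulting $p$-typical orientation of $MU$. We fix the map $MU_*\to BP_*\to\Zp[v]$ that sends the Araki generator $v_n$ to $v$ and the other generators to zero.

\begin{reminder}
An \emph{algebra} over an $\E_\infty$-ring $S$ will mean an augmented $\E_\infty$-$S$-algebra. It may be graded by weights in $\N$, and it is then \emph{connected} if its augmentation ideal vanishes in weight zero. Pushouts of algebras are relative tensor products. Thus the cofiber of $A\to A'$ is $A'\otimes_AS$, and the suspension of $A$ is $\Br A=S\otimes_AS$ (see \cite[\S7]{HL}, which also treats $\E_k$-algebras). In the homotopy category $\Br A$ is a cogroup, and $\Br^2A$ is an abelian cogroup.

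Since $p$ is odd, $K(n)$ is a homotopy commutative $MU$-ring spectrum with coefficients $\F_p[v^{\pm1}]$ \cite{Str}. For an $MU$-module $A$ we write
\[
K_*A=\pi_*(K(n)\otimes_{MU}A)/(v-1).
\]
This is a symmetric monoidal functor to $\Z/(2p-2)$-graded vector spaces, so $K_*\Br A$ is a Hopf algebra for every $MU$-algebra $A$.
\end{reminder}

For a simplicial set $Y$, let $\SP^rY=Y^r/\Sigma_r$ and
\[
R(Y)=\bigoplus_{r\geq0}MU\otimes\Sigma^\infty_+\SP^rY.
\]
This is a graded $\E_\infty$-ring. Put $B=R(*)$, so that $\pi_*B=MU_*[\tau]$ with $\tau$ of weight one and degree zero. If $Y$ is pointed then $R(Y)$ is a connected $B$-algebra. We write $A/\tau$ and $A/(\tau-1)$ for the base changes along the two evident maps $B\to MU$. The first retains the weights; the second is the colimit of the weight pieces along $\tau$. Define
\[
X_d=R(S^d)/\tau=\bigoplus_{r\geq0}MU\otimes\Sigma^\infty(\SP^rS^d/\SP^{r-1}S^d).
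\]

The functor $R$ takes disjoint unions to tensor products over $MU$, and it commutes with geometric realizations. It therefore preserves homotopy colimits. In particular $X_{d+1}\simeq\Br X_d$, with comultiplication induced by the pinch map of the sphere. By the Dold--Thom theorem, $R(S^2)/(\tau-1)$ is the group ring $MU[K(\Z,2)]$.

The next result belongs to a familiar family of dualities between configuration spaces and symmetric products; compare \cite{Kal}.

\begin{proposition}\label{prop:duality}
If $N>k$ is odd, then $K_*\Omega^kS^N$ is isomorphic, as a ring graded by weight and parity, to the weightwise dual of the coalgebra $K_*X_{k+1}$.
\end{proposition}

\begin{proof}
The spectrum $\Sigma^\infty_+\Omega^kS^N$ is the free $\E_k$-ring on $S^{N-k}$ \cite{May,Sna}. So $D_{k,r}$ is the Thom spectrum of $(N-k)\xi$, where $\xi$ is the permutation bundle on the unordered configuration space $\UConf_r(\R^k)$. The product is induced by an open embedding $\R^k\amalg\R^k\to\R^k$. The bundle $(N+1)\xi$ is complex, so multiplicative Thom isomorphisms of even degree let us replace $(N-k)\xi$ by $-(k+1)\xi$.

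The total space $U_r$ of $\xi$ is a manifold with tangent bundle $(k+1)\xi$. Poincar\'e duality now identifies our ring with the compactly supported cohomology $\bigoplus_rK^*_c(U_r)$, with product given by extension by zero.

We can regard $U_r$ as the open subset of $\SP^r(\R^k\times\R)$ on which the $r$ points have distinct images in $\R^k$. Stratify its complement by the multiplicities of these images. Each stratum is a bundle whose fiber has a factor $\SP^m\R\cong\R\times[0,\infty)^{m-1}$ with $m\geq2$, and so has no compactly supported integral cohomology. Hence
\[
K^*_c(U_r)\to K^*_c(\SP^r\R^{k+1})=\widetilde K^*(\SP^rS^{k+1}/\SP^{r-1}S^{k+1})
\]
is an isomorphism. It is natural for open embeddings of subsets of $\R^k$, so it carries the product to the map induced by the pinch map.
\end{proof}

\section{Dieudonn\'e modules and pushouts}\label{sec:pushouts}

Here we construct the spectral sequence that will compute $K_*X_{k+1}$. Unless we say otherwise, Hopf algebras in this section are over $\F_p$, connected for the weight grading, and commutative and cocommutative with the signs given by parity.

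\begin{reminder}\label{rem:dieudonne}
These Hopf algebras form an abelian category. Each splits naturally as $H^{ev}\otimes\Lambda(U)$, where $H^{ev}$ is even and $U$ is the space of odd primitives; see the appendices of \cite{Bou}. We write $PH$ and $QH$ for primitives and indecomposables.

A \emph{covector} on an $\F_p$-algebra is a finitely supported sequence $(\dots,x_2,x_1,x_0)$. Covectors are added as truncated Witt vectors, and the operator $V$ deletes $x_0$. The Dieudonn\'e module $D(H)=\bigoplus_rD_r(H)$ is defined by letting $D_r(H)$ be the group of primitive covectors on $H^{ev}$ in which $x_j$ has weight $r/p^j$. We use the following facts \cite{Sch}, \cite[\S4]{Goe}.
\begin{enumerate}
\item The functor $D$ is exact, and $V$ is induced by the Verschiebung of $H^{ev}$.
\item If $p$th powers vanish on the augmentation ideal of $H^{ev}$, then $D(H)=QH^{ev}$.
\item If $H$ has finite type, the Poincar\'e series of $H^{ev}$ is
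\[
\prod_r\left(\frac{1-t^{pr}}{1-t^r}\right)^{\operatorname{length}D_r(H)}.
\]
\end{enumerate}
When $H$ is $\Z/(2p-2)$-graded, $\zeta\in\F_p^\times$ acts on $H^{ev}$ by $\zeta^\delta$ in degree $2\delta$. This splits $D(H)$ into $V$-stable summands, indexed by a \emph{type} $\delta\in\Z/(p-1)$.
\end{reminder}

The following is an analogue for algebras of the exactness results for fibrations of $H$-spaces in \cite{MS,Bou}, and it is proved with the same spectral sequence.

\begin{proposition}\label{prop:exact}
Let $A\to A'\to A''$ be a cofiber sequence of connected $MU$-algebras. Suppose that $K_*\Br A$, $K_*\Br A'$, and $K_*\Br A''$ are cocommutative. Then
\[
D(K_*\Br A)\to D(K_*\Br A')\to D(K_*\Br A'')
\]
is exact.
\end{proposition}

\begin{proof}
Let $J$ and $C$ be the Hopf kernel and cokernel of $K_*\Br A\to K_*\Br A'$. We must show that $C^{ev}$ injects into $K_*\Br A''$. The algebra $\Br A''$ is the realization of the simplicial cogroup $\Br(A'\otimes A^{\otimes\bullet})$, so there is a spectral sequence of Hopf algebras
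\[
E^2=\Tor^{K_*\Br A}(K_*\Br A',\F_p)\cong C\otimes\Tor^J(\F_p,\F_p)\Longrightarrow K_*\Br A''.
\]
We claim that each $E^r$ has the form $C^{ev}\otimes\Lambda(U)\otimes G$, where
\begin{enumerate}
\item[(a)] $U$ consists of odd primitives of filtration at most one;
\item[(b)] $G$ is even, its augmentation ideal lies in positive filtration, and $p$th powers vanish on that ideal; and
\item[(c)] $V\colon Q_{ps}G\to Q_sG$ is onto for $s\geq r$, where subscripts denote filtration.
\end{enumerate}
This will show that $C^{ev}$ survives. If $J$ is finitely generated, Borel's theorem shows that $\Tor^J(\F_p,\F_p)$ is an exterior algebra on odd classes of filtration one, tensored with a divided power algebra on even classes. The claim for $r=2$ follows by passing to filtered colimits.

Assume the claim for $r$. As $d^r$ is a derivation and a coderivation, its convolution $\alpha$ with the antipode kills decomposables and takes primitive values. The differential vanishes on $C^{ev}\otimes\Lambda(U)$. On $G$ it is given by $d^rx=\sum x'\alpha(x'')$, and $\alpha\colon QG\to U$ is supported in filtrations $r$ and $r+1$.

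Let $U'$ be the image of $\alpha$, and let $\Gamma$ be the divided power Hopf algebra on an even copy of $U'$, with filtration raised by $r$. Then $\alpha$ is the linear part of a Hopf algebra map $G\to\Gamma$. On indecomposables this map is
\[
(\alpha V^a)_{a\geq0}\colon QG\to\bigoplus_{a\geq0}U'.
\]
The components are onto by (c), and they are supported in the disjoint sets of filtrations $\{p^ar,p^a(r+1)\}$. Thus $G\to\Gamma$ is onto, and $G$ is a cofree $\Gamma$-comodule \cite{MM}. The complex $G\otimes\Lambda(U')$ is the cotensor product of $G$ with the Koszul complex $\Gamma\otimes\Lambda(U')\simeq\F_p$. Its homology is therefore the Hopf kernel $G'$ of $G\to\Gamma$, and
\[
E^{r+1}=C^{ev}\otimes\Lambda(U/U')\otimes G'.
\]

Only (c) needs checking. By Reminder~\ref{rem:dieudonne}(1) and (2), $QG'$ is the kernel of $(\alpha V^a)_a$. Given $y\in Q_sG'$ with $s\geq r+1$, choose $x\in Q_{ps}G$ with $Vx=y$. Then $\alpha x=0$ for filtration reasons, and $\alpha V^ax=\alpha V^{a-1}y=0$ for $a\geq1$. So $x\in QG'$.
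\end{proof}

For $t\geq2$, write $h^t(A)=D(K_*\Br^tA)$.

\begin{corollary}\label{cor:ss}
Let $P_\bullet$ be a simplicial connected $MU$-algebra with realization $A$. There is a spectral sequence, compatible with $V$, weights, and types, with
\[
E^2_{s,t}=H_s(h^t(P_\bullet))\Longrightarrow h^{t-s}(A),\qquad d^r\colon E^r_{s,t}\to E^r_{s-r,t-r+1}.
\]
It converges in total degrees $t-s\geq2$. The terms with $t-s=1$ and $t\geq2$ enter only as sources of differentials.
\end{corollary}

\begin{proof}
Let $A_s$ be the skeleta of the realization of the underlying semisimplicial object. We have $A_0=P_0$ and cofiber sequences $A_{s-1}\to A_s\to\Br^sP_s$. For $s\geq1$, Proposition~\ref{prop:exact} gives exact sequences
\[
h^{s+1}(P_s)\to h^2(A_{s-1})\to h^2(A_s)\to h^{s+2}(P_s)\to h^3(A_{s-1})\to\cdots.
\]
These form an exact couple in the stated range, and $h^t$ commutes with filtered colimits. The connecting map $\Br^{s+1}P_{s+1}\to\Br A_s\to\Br^{s+1}P_s$ is induced by the attaching map of a simplex, and so it is the alternating sum of the faces. This identifies $d^1$. Its composite with the next map $\Br^{s+1}P_s\to\Br^2A_{s-1}$ is null, so the higher differentials out of total degree one are also defined on subgroups of $E^2$.
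\end{proof}

\section{Wilson algebras}\label{sec:wilson}

We next resolve $R(S^2)$ by algebras whose iterated bar constructions are all known.

\begin{reminder}\label{rem:RW}
Let $\uBP_{2m}=\Omega^\infty\Sigma^{2m}BP$. For $m\geq0$, the $MU$-homology of its identity component is a polynomial algebra on generators of positive even degree \cite{Wil}. Let $\QQ_m$ be the module of indecomposables. The orientation $\CP^\infty\to\uBP_2$ gives classes $\beta_j\in\QQ_1$ of degree $2j$, for $j\geq1$. Put $b_a=\beta_{p^a}$, and let $w_j$ be the degree-zero class $[v_j]$. We give $b_a$ \emph{level} $1$ and $w_j$ level $1-p^j$, and we multiply these classes by the $\circ$-product. We need three results of Ravenel and Wilson \cite[\S\S3--4]{RW77}; see also \cite{BJW}.
\begin{enumerate}
\item For $m\geq0$, the module $\QQ_m$ is spanned over $MU_*$ by the monomials in the $w_j$ and $b_a$ of level $m$ and positive degree.
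\item For $m\geq1$, the module $\QQ_m$ is the level $m$ part of
\[
MU_*[w_1,w_2,\dots,b_0,b_1,\dots]/(f_1,f_2,\dots).
\]
Here $f_a$ has level $1$ and degree $2p^a$, and its image under $MU_*\to\F_p$ is $\sum_{j=1}^aw_jb_{a-j}^{p^j}$.
\item Modulo the $w_j$, the series $\beta(x)=\sum_{j\geq1}\beta_jx^j$ satisfies $\beta(x+_Fy)=\beta(x)+\beta(y)$, where $F$ is the formal group law.
\end{enumerate}
The images of the $f_a$ over $\F_p$ form a regular sequence. Indeed, the first $a$ of them cut out the union, over $0\leq j\leq a$, of the codimension $a$ subspaces $w_1=\dots=w_j=b_0=\dots=b_{a-j-1}=0$. The Koszul complex on the $f_a$ has finite type in each level, so it is a resolution and remains one after any base change from $MU_*$.
\end{reminder}

Let $S$ be $MU$ or $B$, with weights forgotten. We regard $BP$ as an associative ring spectrum \cite{BM}.

\begin{definition}
An $S$-algebra is \emph{even} if the homotopy of its augmentation ideal lies in positive even degrees. It is a \emph{Wilson algebra} if it is a retract of a group ring $S[\Omega^\infty M]$, where $M$ is a free $BP$-module on generators of positive even degree. A graded algebra is called even, or Wilson, if it becomes so when the weights are forgotten.
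\end{definition}

Tensor products of Wilson algebras are Wilson algebras.

\begin{lemma}\label{lem:bar}
Let $A$ be a Wilson algebra. Then $\pi_*\Br A$ is an exterior algebra on odd generators, and $\Br^2A$ is a Wilson algebra. The double suspension
\[
\sigma\colon Q\pi_*A\to P\pi_*\Br^2A
\]
is an isomorphism, and the same holds after any base change from $\pi_*S$.
\end{lemma}

\begin{proof}
We have $\Br S[\Omega^\infty M]=S[\Omega^\infty\Sigma M]$, so $\Br^2A$ is Wilson. The ring $\pi_*A$ is a retract of a polynomial ring. The K\"unneth spectral sequence for $\Br A$ is therefore exterior on a copy of $Q\pi_*A$ in filtration one. It collapses, and odd classes square to zero. The spectral sequence for $\Br^2A$ is then a divided power Hopf algebra on $\sigma Q\pi_*A$, and it collapses because it is even. Over any ring, the primitives in the divided power coalgebra on a projective module are its linear elements.
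\end{proof}

For the spaces $\uBP_{2m}$, the map $\sigma$ is multiplication by $\pm b_0$ \cite{RW77}. The calculation of primitives above also applies to $A=MU[\uBP_0]$, whose homotopy is a polynomial ring over the group ring of $\Zp$. With Reminder~\ref{rem:RW}(1) it gives
\begin{equation}\label{eq:prim}
P(MU_*\uBP_2)=b_0\cdot\{\text{polynomials of level $0$}\}\subset\QQ_1.
\end{equation}

\begin{lemma}\label{lem:lift}
Suppose that $A$ is either a group ring $S[\Omega^\infty M]$ as above, or is built from $S$ by attaching $\E_\infty$-cells of even dimension. If $A'\to A''$ is a map of even algebras that is onto on homotopy, then every map $A\to A''$ lifts to $A'$.

Consequently, an even algebra built from cells of even dimension is a Wilson algebra.
\end{lemma}

\begin{proof}
The fiber of $A'\to A''$ has no odd homotopy, so there is no obstruction to lifting over an even cell. A map $S[\Omega^\infty M]\to A''$ is a map of spectra from $M$ to the fiber of $gl_1A''\to gl_1S$. That fiber has the homotopy groups of the augmentation ideal, and $M$ has even cells, so the same argument applies.

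This description of maps also shows that every even algebra $A$ receives a map from some $S[\Omega^\infty M]$ that is onto on homotopy. If $A$ has even cells, we can lift its identity map.
\end{proof}

\begin{proposition}\label{prop:resolution}
There is an augmented simplicial object $P_\bullet\to R(S^2)$, in which each $P_s$ is a connected graded Wilson $B$-algebra, that induces a resolution on homotopy groups.

There is also a simplicial $BP$-module $M_\bullet\to H\Zp$, levelwise free on generators of nonnegative even degree and inducing a resolution on homotopy groups, together with a map over $MU[K(\Z,2)]$
\[
W_\bullet:=MU[\Omega^\infty\Sigma^2M_\bullet]\longrightarrow P_\bullet/(\tau-1).
\]
\end{proposition}

\begin{proof}
For $m,r\geq1$, start with the free graded $B$-algebra on a class of degree $2m$ and weight $r$. As in Priddy's construction \cite{Pri}, repeatedly attach graded cells to kill all odd homotopy. The result $T(m,r)$ is connected, and it is Wilson by Lemma~\ref{lem:lift}. Any class of this degree and weight in the augmentation ideal of an even graded algebra is in the image of a map from $T(m,r)$.

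We build $P_\bullet$ by the usual induction on skeleta \cite[\S7.2.1]{HA}. Let $L_s$ be the latching object and $Z_s$ the matching object over $R(S^2)$. The latter is an iterated pullback along the maps $P_j\to Z_j$ for $j<s$, which by induction are onto on homotopy. So $Z_s$ is even, and $\pi_*Z_s$ is the matching object of $\pi_*P_\bullet$. Let $P_s$ be the tensor product of $L_s$ with enough algebras $T(m,r)$ to make $\pi_*P_s\to\pi_*Z_s$ onto. Then each $P_s$ is a tensor product of algebras $T(m,r)$, and $\pi_*P_\bullet\to\pi_*R(S^2)$ is a trivial Kan fibration.

The same induction with free $BP$-modules produces $M_\bullet$. Each $W_s$ is then the tensor product of its latching object with an algebra $MU[\Omega^\infty M]$. Setting $\tau=1$ is a filtered colimit, so it preserves matching objects and surjections on homotopy. Lemma~\ref{lem:lift} now constructs the required map by induction on $s$.
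\end{proof}

\section{Weights and degrees}\label{sec:linear}

We now compute the spectral sequence of Corollary~\ref{cor:ss} for the resolution $P_\bullet/\tau$ of $X_2$. An element of weight $r$ and degree $2\delta$ will be said to have \emph{bidegree} $(r,\delta)$.

\subsection{A family of Dieudonn\'e modules}

\begin{definition}
For a connected graded Wilson $B$-algebra $A$, put
\begin{align*}
Y^l(A)&=\Zp[v]\otimes_{MU_*}Q\pi_*\Br^{2l-2}A&&(l\geq1),\\
\D^l(A)&=\operatorname{coker}\bigl(p\sigma\colon Y^{l-1}(A)\to Y^l(A)\bigr)&&(l\geq2).
\end{align*}
We use the same notation, without $\tau$ or weights, for Wilson $MU$-algebras.
\end{definition}

The bigraded $\Zp[v,\tau]$-module $Y^l(A)$ is projective and bounded below, hence free. The map $p\sigma$ is an isomorphism after inverting $p$, because primitives and indecomposables agree rationally.

A \emph{coefficient ring} $\Lambda$ will mean $\Zp[v^{1/p^\infty},\tau^{1/p^\infty}]$, or a quotient in which one or both variables, together with their roots, are set equal to $0$ or $1$. The next lemma uses Fontaine's description of covectors by logarithms \cite{Fon}; for the formula in (2), compare \cite{Goe}.

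\begin{lemma}\label{lem:V}
Let $H$ be $\Lambda\otimes\pi_*\Br^2A$ for a Wilson algebra $A$, or let $H=\Lambda\otimes MU_*\uBP_2$.
\begin{enumerate}
\item The group $QH/p\,PH$ embeds, naturally in $H$ and $\Lambda$, in the primitive covectors on $H/p$. The operator $V$ maps it onto itself, with kernel $PH/p$. This operator divides all gradings by $p$, and $V(\lambda x)=\lambda^{1/p}Vx$ for monomials $\lambda$ in $v$ and $\tau$.
\item For the spaces $\uBP_{2m}$, the operator $V$ acts on monomials by the substitution $w_j\mapsto w_j$, $b_a\mapsto b_{a-1}$, where $b_{-1}=0$.
\item If $A$ is connected graded, $v=1$, and $\tau=0$, then $QH/p\,PH=D(H/p)$. Elements of degree $2\delta$ give elements of type $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Send a covector on $H/p$ to $\sum_jp^{-j}\tilde x_j^{\,p^j}\in H[1/p]/pH$, where $\tilde x_j$ lifts $x_j$. This is well defined, and it is additive because it is a rescaled ghost component. The ring $H/p$ is reduced. Looking at the largest $j$ with $x_j\neq0$ shows that the map is injective. By descending induction on $j$, it also shows that if the image is homogeneous of some grading, then $x_j$ is homogeneous of $p^{-j}$ times that grading.

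On the other hand, $QH$ embeds in $QH[1/p]=PH[1/p]$, and this embeds $QH/p\,PH$ in $H[1/p]/pH$. We claim that its elements come from covectors, and that $V$ maps it onto itself. These claims pass to tensor products and retracts, so it suffices to treat $\uBP_{2m}$.

A monomial $w^Ib_{a_1}\cdots b_{a_c}$ comes from a map $(\CP^\infty)^c\to\uBP_{2m}$. That map gives a grouplike series $\gamma\in H[[t_1,\dots,t_c]]$, and the monomial is the coefficient of $t^J$ for $J=(p^{a_1},\dots,p^{a_c})$. Its primitive representative in $H[1/p]$ is the coefficient $\ell_J$ of $t^J$ in $\log\gamma$. Write $\gamma$ as a product $\prod_{J\neq0}\mathrm{AH}(x_Jt^J)$ of Artin--Hasse exponentials, with $x_J\in H$. Then
\[
\ell_J=\sum_{p^j\mid J}p^{-j}x_{J/p^j}^{p^j}.
\]
Thus $\ell_J$ comes from a covector, and $V\ell_J$ is $\ell_{J/p}$ if $p\mid J$ and is zero otherwise. Multiplication by a monomial $\lambda$ multiplies the $j$th entry of a covector by $\lambda^{1/p^j}$. This proves the claims and (2).

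The covectors obtained are primitive, by the injectivity above applied to $H\otimes H$. Those killed by $V$ are the ones with image in $H/pH$, and these form $PH/p$. This proves (1).

For (3), take $y\in D_r(H/p)$. By induction on $r$ and the surjectivity of $V$, we can subtract an element of $QH/p\,PH$ to arrange that $Vy=0$. Then $y$ is a primitive of $H/p$, and it lifts to $PH$ by Lemma~\ref{lem:bar}. The assertion about types follows from the homogeneity of the entries.
\end{proof}

From now on $Y^l$ and $\D^l$ denote the chain complexes of $Y^l(P_\bullet)$ and $\D^l(P_\bullet)$. Lemmas~\ref{lem:bar} and \ref{lem:V} give, for $l\geq2$,
\begin{equation}\label{eq:E1}
h^{2l-2}(P_\bullet/\tau)=\D^l|_{v=1,\tau=0},\qquad h^{2l-1}(P_\bullet/\tau)=0.
\end{equation}

\subsection{Comparison of filtrations}

Let $\bar Y^l$ and $\bar\D^l$ be the bigraded complexes obtained by setting $v=\tau=0$.

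\begin{lemma}\label{lem:range}
The groups $H_j(\bar Y^l)$ and $H_j(\bar\D^l)$ vanish in bidegree $(r,\delta)$ unless $j<l$, the weight $r$ is a power of $p$, and $r\leq\delta\leq lr$.
\end{lemma}

\begin{proof}
The homotopy of $R(S^2)=\bigoplus_rMU\otimes\Sigma^\infty_+\CP^r$ is free over $\pi_*B$. Its base change to $\Zp$, with $\tau=0$, is the divided power algebra on a class of bidegree $(1,1)$. This is a complete intersection, with generators $\gamma_{p^i}$ and relations $\gamma_{p^{i-1}}^p=(\text{unit})\cdot p\gamma_{p^i}$. The complex $\bar Y^1$ computes its derived indecomposables. These are concentrated in homological degree zero, with $\Zp$ in bidegree $(1,1)$ and $\Z/p$ in bidegree $(p^i,p^i)$ for each $i\geq1$.

For $l\geq2$, filter $\bar\D^l$ by the kernels of the powers of $V$. By Lemma~\ref{lem:V} this filtration is exhaustive. Its subquotients are copies of $\bar Y^{l-1}/p$, with bidegree $(r,\delta)$ moved to $(p^ar,p^a(\delta+1))$ for $a\geq0$. We also have an exact sequence
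\[
0\to\bar Y^{l-1}\xrightarrow{p\sigma}\bar Y^l\to\bar\D^l\to0,
\]
in which the first map raises $\delta$ by one. The result follows by induction.
\end{proof}

We will use this through the following filtrations. Call $Z\subset\N^2$ \emph{closed} if it is stable under decreasing either coordinate. Let $\D^l\langle Z\rangle$ be the submodule generated by the homogeneous elements with bidegree in $Z$. If $Z$ and $Z\amalg\{\zeta\}$ are both closed, then
\begin{equation}\label{eq:gr}
\D^l\langle Z\amalg\{\zeta\}\rangle/\D^l\langle Z\rangle\cong\Zp[v,\tau]\otimes\bar\D^l_\zeta.
\end{equation}
These inclusions and identifications persist after base change to any coefficient ring. To see this, note that the corresponding statements are clear for the free modules $Y^l$ and $Y^{l-1}$, where we shift the degree of the latter. The map $p\sigma$ is injective on each of their subquotients, over any coefficient ring, because it is a rational isomorphism of torsion-free modules.

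Together with Lemma~\ref{lem:range}, this shows that over any coefficient ring
\begin{equation}\label{eq:vanish}
H_j(\Lambda\otimes\D^l)=0\quad\text{for }j\geq l.
\end{equation}

Let $\sk_i$ denote the submodule generated by the elements with $\delta<p^{i+1}$. It makes sense for graded $\Zp[v]$-modules without weights, and it commutes with setting $\tau=1$. The operator $V$ carries $\sk_i$ into $\sk_{i-1}$, as we see by applying Lemma~\ref{lem:V} before setting $v=1$.

\begin{proposition}\label{prop:compare}
Suppose that $2\leq l<p$. Then $\D^l|_{v=1,\tau=0}$ is acyclic in weights that are not powers of $p$. The tower formed by its parts of weight $p^i$, under $V$, is quasi-isomorphic to the tower $(\sk_i\D^l/\sk_{i-1}\D^l)|_{v=\tau=1}$, compatibly with types.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:gr} and Lemma~\ref{lem:range}. Set $v=\tau=1$ and consider the subcomplexes
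\[
F_i=\D^l\langle r\leq p^i\rangle\ \supset\ \D^l\langle r\leq p^i,\ \delta<p^{i+1}\rangle\ \subset\ \sk_i\D^l.
\]
The operator $V$ lowers $i$ by one in all three. Since $l<p$, the conditions $r\leq p^i$ and $\delta<p^{i+1}$ are equivalent for the bidegrees allowed by Lemma~\ref{lem:range}. By \eqref{eq:gr}, both inclusions are quasi-isomorphisms.

Now take $\Lambda=\Zp[\tau^{1/p^\infty}]$, with $v=1$. The weight $p^i$ part of $\Lambda\otimes\D^l$ maps isomorphically to $F_i$ when we set $\tau=1$. When we set $\tau=0$, it maps onto the weight $p^i$ part of $\D^l|_{v=1,\tau=0}$. Both maps commute with $V$. We obtain a surjection from $F_i/F_{i-1}$ to the latter complex. Its kernel is $\D^l\langle r<p^i\rangle/F_{i-1}$, which is acyclic by Lemma~\ref{lem:range}. All of these maps preserve $\delta$ modulo $p-1$.
\end{proof}

\subsection{The unfiltered calculation}

The weights have now disappeared from the problem, and we can use $W_\bullet$ in place of $P_\bullet$. Put $f_0=pb_0$, and set $b_a=0$ for $a<0$.

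\begin{lemma}\label{lem:relations}
Over $\Zp[v]$ and modulo the $w_j$, the element $f_a$ is a linear combination of $b_0,\dots,b_a$ in which the coefficient of $b_a$ is $p$ times a unit. At $v=1$, the quotient of the span of $b_0,\dots,b_i$ by $f_0,\dots,f_i$ is isomorphic to $\OO/\pi^{i+1}$, by $b_a\mapsto\pi^{i-a}$.
\end{lemma}

\begin{proof}
Level and degree force $f_a$ to be such a linear combination. Its leading coefficient is divisible by $p$, by Reminder~\ref{rem:RW}(2). We have $[p](x)=px+_Fvx^{p^n}$, so Reminder~\ref{rem:RW}(3) gives $p\beta(x)=\beta(px)+\beta(vx^{p^n})$. Taking the coefficient of $x^{p^a}$, for $a\geq1$, shows that
\[
(p-p^{p^a})b_a-v^{p^{a-n}}b_{a-n}
\]
is a combination of $f_1,\dots,f_a$. The leading coefficient of $f_a$ is therefore $p$ times a unit.

At $v=1$ the quotient thus has order $p^{i+1}$, and $b_a$ is killed by $p^{a+1}$. Since $p^a\geq a+1$, the relations $pb_a=b_{a-n}$ hold in it. These relations present $\OO/\pi^{i+1}$, which has the same order.
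\end{proof}

\begin{proposition}\label{prop:koszul}
Suppose that $2\leq l<p$. Then the tower $(\sk_i\D^l/\sk_{i-1}\D^l)|_{v=\tau=1}$ is quasi-isomorphic to the tower $C^l(i)$ of \eqref{eq:C}, and its homology has type $l$.
\end{proposition}

\begin{proof}
We set $\tau=1$ throughout. Every complex below has a filtration by the degree of generators, as in \eqref{eq:gr}. So a map between two of them that is a quasi-isomorphism at $v=0$ is a quasi-isomorphism on each $\sk_i$, and remains one at $v=1$.

Let $BP_*$ act through $v_j\mapsto w_j$, and give $\pi_{2m}M_\bullet$ level $-m$ and degree zero. Then $Y^l(W_\bullet)$ is the level $l$ part of
\[
\Zp[v][w,b]/(f_1,f_2,\dots)\otimes_{BP_*}\pi_*M_\bullet,
\]
and $\D^l(W_\bullet)$ is obtained by also dividing by $f_0$. The complex $\pi_*M_\bullet$ is a free resolution of $\Zp$. We can therefore compute the homology of $Y^1(W_\bullet)$ from the Koszul complex on $f_1,f_2,\dots$, reduced modulo the $w_j$. At $v=0$, Lemma~\ref{lem:relations} shows that it is $\Zp b_0\oplus\bigoplus_{a\geq1}\F_pb_a$, in homological degree zero. This maps isomorphically to $QH_*(\CP^\infty;\Zp)$, which is also the homology of $Y^1$ at $v=0$, as in Lemma~\ref{lem:range}. The filtrations and exact sequences in the proof of that lemma are natural. They show inductively that $\D^l(W_\bullet)\to\D^l$ is a quasi-isomorphism at $v=0$ for every $l\geq2$.

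Now let $\KK$ be the Koszul complex over $\Zp[v][w,b]$ on generators $\epsilon_0,\epsilon_1,\dots$, with $d\epsilon_a=f_a$. Multiplication by $pb_0$ is injective on $\QQ_{m-1}$ for $m\geq2$, also after base change to $\Zp[v]$ or $\Zp$. So in levels $m\geq2$ the complex $\KK$ is a resolution, also at $v=0$. It is free over $BP_*$. Taking level $l$ parts gives maps
\begin{equation}\label{eq:zigzag}
\D^l\longleftarrow\D^l(W_\bullet)\longleftarrow(\KK\otimes_{BP_*}\pi_*M_\bullet)_l\longrightarrow(\KK/w)_l,
\end{equation}
all of which are quasi-isomorphisms at $v=0$.

Extend scalars to $\Zp[v^{1/p^\infty}]$. By \eqref{eq:prim}, the level one part of the quotient by $(f_0,f_1,\dots)$ is the group $QH/p\,PH$ for $\uBP_2$. Lemma~\ref{lem:V} then shows that the ring endomorphism
\[
V\colon\ v\mapsto v^{1/p},\quad w_j\mapsto w_j,\quad b_a\mapsto b_{a-1}
\]
sends $f_a$ to some homogeneous combination $\sum_cg_{ac}f_c$. Define $V\epsilon_a=\sum_cg_{ac}\epsilon_c$. This extends $V$ to an endomorphism of the differential graded algebra $\KK$ that divides degrees by $p$, and the maps \eqref{eq:zigzag} commute with it.

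Let $U(i)$ be the two-term complex spanned by the $\epsilon_a$ and $b_a$ with $a\leq i$, modulo the $w_j$ and at $v=1$. Since $l<p$, a monomial of length $l$ in the $\epsilon_a$ and $b_a$ has $\delta<p^{i+1}$ exactly when all of its indices are at most $i$. So $\sk_i(\KK/w)_l=\Sym^lU(i)$, and all such monomials have $\delta\equiv l$ modulo $p-1$.

By Lemma~\ref{lem:relations}, the pairs $U(i-1)\subset U(i)$, with the maps $V$, form a levelwise free resolution of the tower of pairs $\pi\OO/\pi^{i+1}\subset\OO/\pi^{i+1}$ under reduction. The two-term complexes in \eqref{eq:C} form another. Both receive quasi-isomorphisms from a projective resolution of this diagram. For $l<p$ the functor $\Sym^l$ is a retract of a tensor power, so it preserves quasi-isomorphisms between bounded below complexes of free modules. The two towers of quotients are therefore quasi-isomorphic.
\end{proof}

\begin{theorem}\label{thm:dieudonne}
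Suppose that $3\leq k<p$. Then $D(K_*X_{k+1})$ is concentrated in weights that are powers of $p$, and
\[
D_{p^i}(K_*X_{k+1})\cong\bigoplus_{2l-j=k+1}H_j\bigl(C^l(i)\bigr).
\]
The operator $V$ is induced by the maps $C^l(i)\to C^l(i-1)$.
\end{theorem}

\begin{proof}
The module in question is $h^{k-1}(X_2)$, and $X_2$ is the realization of $P_\bullet/\tau$. By \eqref{eq:E1}, the spectral sequence of Corollary~\ref{cor:ss} is concentrated in the groups
\[
E^2_{j,2l-2}=H_j(\D^l|_{v=1,\tau=0}),\qquad l\geq2.
\]
By \eqref{eq:vanish}, a nonzero term of total degree $2l-2-j\leq k-1$ has $l\leq k<p$. The differentials $d^r$ with $r\geq2$ strictly decrease $l$. So a differential entering or leaving total degree $k-1$ connects two different values of $l$ between $2$ and $p-1$.

By Propositions~\ref{prop:compare} and \ref{prop:koszul}, the source and target then have different types, and the differential is zero. For the same reason, the decomposition by types splits the filtration on the abutment. The two propositions identify the summands. Finally, $C^l(i)$ vanishes in degrees $j\geq l$, so the terms of the stated sum with $l>k$ are zero.
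\end{proof}

\section{The Pontryagin ring}\label{sec:ring}

It remains to compute the homology of the towers $C^l(i)$. For $0\leq s<n$, let
\[
q_s=q_s(i)=\#\{x\mid 0\leq x\leq i,\ x\equiv s\bmod n\},
\]
so that $q_0\geq q_1\geq\dots\geq q_{n-1}\geq q_0-1$. For a set $T$ of indices, let $q_T=\sum_{s\in T}q_s$.

\begin{definition}\label{def:intervals}
Consider triples $(\alpha,T,\nu)$, where $\alpha=(\alpha_0,\dots,\alpha_{n-1})\in\N^n$ has $a:=\alpha_0\geq1$, the set $T$ is contained in the support of $\alpha$, and $\nu\in\Z$. Let $m$ be the largest element of the support. Define functions $\lambda$ and $\mu$ of $i$ by the following table.
\[
\begin{array}{l|c|c}
&\lambda&\mu\\\hline
0\notin T,\ m\notin T&0&\min(a,q_m)\\
0\in T,\ m\notin T&0&\min(a-1,q_m)\\
0\notin T,\ m\in T&\max(a-q_m,0)&a-1\text{ if }q_0=q_m<a,\text{ otherwise }a\\
0\in T,\ m\in T&\max(a-q_0,0)&a-1
\end{array}
\]
Put
\[
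I(\alpha,T,\nu)=\{i\geq0\mid\lambda(i)\leq\nu-q_T(i)<\mu(i)\}.
\]
The functions $\lambda+q_T$ and $\mu+q_T$ are nondecreasing, so this is an interval. Let $\mathcal I_k$ be the family of nonempty intervals indexed by the triples with $2|\alpha|-|T|=k+1$, where $|\alpha|=\sum\alpha_s$.
\end{definition}

\begin{lemma}\label{lem:images}
For $i'\leq i$, the length of the image of
\[
\bigoplus_{2l-j=k+1}H_j(C^l(i))\to\bigoplus_{2l-j=k+1}H_j(C^l(i'))
\]
is the number of intervals in $\mathcal I_k$ that contain both $i'$ and $i$.
\end{lemma}

\begin{proof}
The elements $y_s=\pi^s$, for $0\leq s<n$, are a basis of $\OO$. The ideal $\pi\OO$ has basis $py_0,y_1,\dots,y_{n-1}$, and $\pi^{i+1}\OO$ has basis $\eta_s=p^{q_s}y_s$. So $C^l(i)$ splits according to multidegrees $\alpha$ with $|\alpha|=l$, and only those with $a\geq1$ contribute.

Suppress the factors $y_s$ from the notation. The summand for $\alpha$ is a direct sum of cyclic groups, generated by the exterior monomials $\eta_T$ for $T$ in the support of $\alpha$. The order of $\eta_T$ is $p^a$ if $0\notin T$, and $p^{a-1}$ if $0\in T$. The differential is $d\eta_s=p^{q_s}$. The map to stage $i'$ multiplies $\eta_s$ by $p^{\Delta_s}$, where $\Delta_s=q_s(i)-q_s(i')$.

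We will exhibit one cyclic subquotient $p^\lambda\Z/p^\mu\Z$ of the homology for each $T$. It lies in homological degree $|T|$, and the map to stage $i'$ multiplies by $p^{q_T(i)-q_T(i')}$ on it. The length of the image for this subquotient is the number of $\nu$ with $i,i'\in I(\alpha,T,\nu)$. If $m=0$, the complex is $p^{q_0}\colon\Z/p^{a-1}\to\Z/p^a$, and its homology is given by the first and last rows of the table.

Suppose that $m>0$. For $s<m$ in the support, the element $\theta_s=\eta_s-p^{q_s-q_m}\eta_m$ is a cycle, and the map to stage $i'$ sends it to $p^{\Delta_s}\theta_s$. The tower is thus the tensor product of the exterior algebra on the $\theta_s$ with $0<s<m$ and the complex spanned by $1,\eta_0,\eta_m,\eta_0\eta_m$. For the latter complex, $H_0$ and $H_2$ are given by the first and last rows.

Its $1$-cycles are generated by $\theta_0$ and $p^{\max(a-q_m,0)}\eta_m$, and its boundaries in that degree by $p^{q_m}\theta_0$. We also have
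\[
p^{a-1}\theta_0=-p^{a-1+q_0-q_m}\eta_m.
\]
It follows that the subgroup $H'\subset H_1$ represented by multiples of $\eta_m$ is given by the third row. The quotient $H_1/H'$, generated by $\theta_0$, is given by the second.

We must check that the lengths of images add in this extension. Fix a monomial in the other $\theta_s$, which the map to stage $i'$ multiplies by $p^c$. The image at stage $i'$ is generated by $p^{c+\Delta_0}\theta_0$ and the image of $H'$. We need that its intersection with $H'$ is the image of $H'$. A nonzero multiple of $\theta_0$ can lie in $H'$ only if $q_0(i')=q_m(i')\geq a$, and it is then a unit multiple of $p^{a-1}\theta_0=-p^{a-1}\eta_m$. If it is a multiple of $p^{c+\Delta_0}\theta_0$, then $c+\Delta_0\leq a-1$. In this situation $\Delta_m\leq\Delta_0$, and the image of $H'$ is generated by $p^{c+\Delta_m}\eta_m$. So that image already contains $p^{a-1}\eta_m$.
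\end{proof}

\begin{theorem}\label{thm:ring}
Suppose that $3\leq k<p$ and that $N>k$ is odd. Then there is an isomorphism of rings
\[
K_*\Omega^kS^N\cong\Lambda(U)\otimes\bigotimes_{I\in\mathcal I_k}\F_p[x_I]\big/\bigl(x_I^{p^{|I|}}\bigr),
\]
where $U$ is odd and $x_I$ is even of weight $p^{\min I}$. No relation is imposed when $I$ is infinite.
\end{theorem}

\begin{proof}
Let $H=K_*X_{k+1}$. By Proposition~\ref{prop:duality} and Reminder~\ref{rem:dieudonne}, our ring is the tensor product of an exterior algebra on odd generators and the dual of $H^{ev}$. By Borel's theorem \cite{MM}, this dual is a tensor product of rings $\F_p[x]/(x^{p^h})$ with $1\leq h\leq\infty$.

After dividing weights by $p^c$, its subring of $p^c$th powers is dual to the image of $V^c$ on $H^{ev}$. That image has Dieudonn\'e module $V^cD(H)$. Comparing Poincar\'e series, we find that the length of $V^cD(H)$ in weight $r$ is the number of generators $x$ for which $r=p^j\operatorname{weight}(x)$ with $0\leq j<h-c$.

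Taking $c=0$, Theorem~\ref{thm:dieudonne} shows that every generator has some weight $p^b$. Attach to it the interval $[b,b+h)$. The number of these intervals containing both $i'$ and $i$ is the length of the image of $V^{i-i'}\colon D_{p^i}(H)\to D_{p^{i'}}(H)$. These finite numbers determine a family of intervals, and by Lemma~\ref{lem:images} that family is $\mathcal I_k$.
\end{proof}

\begin{theorem}\label{thm:series}
In Theorem~\ref{thm:ring}, the number of intervals containing $i$ is $e_{k,i}$. The space $U$ is finite-dimensional; it has dimension $o_{k,i}$ in weight $p^i$ and is zero in all other weights. The number of infinite intervals is $\binom{n+(k-1)/2}{n}$ for odd $k$, and zero for even $k$. The Poincar\'e series of $K_*\Omega^kS^N$, by weight and parity, is
\[
\Pi_k(t)=\prod_{i\geq0}\bigl(1+zt^{p^i}\bigr)^{o_{k,i}}\left(\frac{1-t^{p^{i+1}}}{1-t^{p^i}}\right)^{e_{k,i}},\qquad z^2=1.
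\]
\end{theorem}

\begin{proof}
Consider a multidegree $\alpha$ whose support has $c+1$ elements. In the table, the values of $\mu-\lambda$ in the two middle rows have the same sum as those in the two outer rows. So $\alpha$ contributes
\[
u^{2|\alpha|}(1+u^{-1})^c\Bigl(\min(a,q_m)+u^{-1}\bigl(\min(a,q_0)-1\bigr)\Bigr)
\]
to $\sum_{l,j}\operatorname{length}H_j(C^l(i))\,u^{2l-j}$. Summing over $\alpha_s\geq1$, each nonzero index $s$ in the support contributes a factor $(1+u^{-1})u^2/(1-u^2)=u/(1-u)$. Summing over all subsets of a set of $g$ nonzero indices therefore gives $(1-u)^{-g}$.

Write $i=qn+\rho$. Then $\min(a,q_0)-1=\min(a-1,q)$. Also $\min(a,q_m)$ equals $\min(a,q)$, increased by one when $a>q$ and $m\leq\rho$. The total is
\[
\frac1{(1-u)^n}\sum_{a\geq1}\bigl(u^{2a}\min(a,q)+u^{2a-1}\min(a-1,q)\bigr)+\frac1{(1-u)^\rho}\sum_{a>q}u^{2a}
\]
with the first term multiplied by $1-u$, because only the $n-1$ nonzero indices are available. The first sum over $a$ equals $u^2(1-u^{2q})/\bigl((1-u)(1-u^2)\bigr)$. The total is thus $u^2$ times the right side of \eqref{eq:e}, which proves the first assertion.

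Each $D_{k,r}$ is a finite spectrum, so its Euler characteristic in $K$-theory is its rational Euler characteristic. The rational homology of $\Omega^kS^N$ is free graded-commutative on one class of weight one and degree $N-k$. Hence
\[
\prod_r(1-t^r)^{\dim U_r}\prod_{i\geq0}\left(\frac{1-t^{p^{i+1}}}{1-t^{p^i}}\right)^{e_{k,i}}=(1-t)^{(-1)^k}.
\]
Since $e_{k,0}$ is $1$ for odd $k$ and $0$ for even $k$, comparing exponents gives the stated dimensions of $U$, and with them the series $\Pi_k$. By \eqref{eq:e}, the number $e_{k,i}$ is independent of $i$ once $2q\geq k$, so $U$ is finite-dimensional.

If $T\neq\emptyset$ then $q_T(i)$ tends to infinity, and the intervals are finite. If $T=\emptyset$ then $k+1=2|\alpha|$, and there is one infinite interval for each $0\leq\nu<\alpha_0$. Finally, $\sum_{|\alpha|=l}\alpha_0=\binom{n+l-1}{n}$.
\end{proof}

\section{Special cases}\label{sec:cases}

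\subsection{Few loops}

\begin{example}
The case $k=2$ is outside the range of our proof, but the formulas still make sense. They give exterior generators in weights $1,p,\dots,p^n$, and one generator $y_i$ of weight $p^i$, with $y_i^{p^n}=0$, for each $i\geq1$. This is Yamaguchi's answer \cite{Yam}.
\end{example}

\begin{example}
For $k=3$, a case treated by Tamaki \cite{Tam}, we obtain polynomial generators in weights $1,p,\dots,p^n$, and $i$ exterior generators of weight $p^i$ for $1\leq i\leq n$. For each pair $(i,h)$ with $1\leq h<n$ and $i+h>n$, there is also one factor $\F_p[x]/(x^{p^h})$ with $x$ of weight $p^i$.
\end{example}

\begin{example}
For $k=5$ and $p\geq7$ there are $\binom{n+2}2$ polynomial generators. The number of exterior generators of weight $p^i$ is
\[
o_{5,i}=\begin{cases}
\binom{i+2}3+i&\text{if }0\leq i<n,\\[2pt]
\binom{n+1}3+n&\text{if }i=n,\\
i-n&\text{if }n<i\leq2n,\\
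0&\text{if }i>2n.
\end{cases}
\]
\end{example}

\subsection{Low height and low weight}

\begin{example}
Let $n=1$, the case treated by Langsetmo \cite{Lan}. For $k=2l+1$ we obtain polynomial generators in weights $1,\dots,p^l$ and exterior generators in weights $p,\dots,p^l$. For $k=2l$ we obtain exterior generators in weights $1,\dots,p^l$, and one factor $\F_p[x]/(x^{p^l})$ in each weight $p^i$ with $i\geq1$.
\end{example}

\begin{remark}\label{rmk:sharp}
For $n\geq2$ and $k=2l+1$, our formula gives $\dim K_1D_{k,p}=l$. The calculation of the $p$th Snaith summand in \cite{BHK}, which is valid for all $k$, gives
\[
\dim K_1D_{k,p}=\min\left(l,\frac{p^n-1}{p-1}\right).
\]
The two agree in our range. They disagree for large $k$, so Theorem~\ref{thm:series} cannot hold without some restriction on the prime.
\end{remark}

\subsection{Even spheres and configuration spaces}

\begin{corollary}
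Suppose that $4\leq k<p$ and that $N>k$ is even. Then the Poincar\'e series of $K_*\Omega^kS^N$, by weight and parity, is $\Pi_{k-1}(t)\,\Pi_k(t^2)$.
\end{corollary}

\begin{proof}
Let $x$ be the bottom class of the free $\E_k$-ring on $S^{N-k}$. This ring receives a weight-preserving map from the tensor product of the free $\E_{k-1}$-ring on $x$ and the free $\E_k$-ring on the Browder bracket $[x,x]$. By \cite[Theorem III.3.1]{CLM} the map is a $p$-local equivalence; it is the stable form of Serre's splitting $\Omega^kS^N\simeq\Omega^{k-1}S^{N-1}\times\Omega^kS^{2N-1}$. The bracket has weight two, and Theorem~\ref{thm:series} applies to both factors.
\end{proof}

\begin{corollary}
Suppose that $3\leq k<p$. At every height,
\[
\sum_r\sum_{\varepsilon=0,1}\dim K_\varepsilon\bigl(\UConf_r(\R^k)\bigr)z^\varepsilon t^r=
\begin{cases}
\Pi_k(t)&\text{if $k$ is odd},\\
\Pi_{k-1}(t)\,\Pi_k(t^2)&\text{if $k$ is even}.
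\end{cases}
\]
\end{corollary}

\begin{proof}
For $N=k+2$, the spectrum $D_{k,r}$ is the Thom spectrum of the complex bundle $2\xi$ over $\UConf_r(\R^k)$. Apply the Thom isomorphism.
\end{proof}

\end{document}
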